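\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Mfd}{\mathrm{Mfd}}
\newcommand{\Top}{\mathrm{Top}}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Imm}{Imm}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\CE}{CE}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\inter}{int}
\DeclareMathOperator*{\hocolim}{hocolim}

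\title[The Farrell--Jones Conjecture for unstable pseudoisotopies]{On the Farrell--Jones Conjecture for unstable pseudoisotopies: assembly over graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Farrell--Jones theorem for pseudoisotopies which holds in all degrees and without stabilisation. The pseudoisotopy space of a compact smooth manifold of even dimension at least six is assembled from thickened graphs, up to an error term given by linear algebraic $K$-theory. For an aspherical manifold, the error term vanishes whenever the fundamental group satisfies the $K$-theoretic Farrell--Jones Conjecture.
\end{abstract}

\maketitle

\section{Introduction}

Surgery theory describes the automorphisms of a high-dimensional manifold only up to pseudoisotopy. To reach the automorphism groups themselves, one has to understand the \emph{pseudoisotopy space} $C(M)$ of a compact smooth $d$-manifold $M$. This is the group of diffeomorphisms of $M\times[0,1]$ which are the identity near $M\times\{0\}\cup\partial M\times[0,1]$. The stable pseudoisotopy space $\hocolim_k C(M\times D^k)$ is determined by Waldhausen's algebraic $K$-theory of spaces \cite{WJR}, and by Igusa's theorem it agrees with $C(M)$ up to a degree of about $d/3$ \cite{Igusa}.

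Farrell and Jones discovered that the stable pseudoisotopies of a closed negatively curved manifold are concentrated near its closed geodesics \cite{FJ87}. Their isomorphism conjecture \cite{FJ93} predicts that stable pseudoisotopy theory can always be assembled from the virtually cyclic subgroups of the fundamental group. Ullmann and Winges proved this for virtually poly-$\ZZ$-groups \cite{UW}, and many further cases followed \cite{ELPUW,KUWW,BKW}.

These theorems say nothing about $C(M)$ outside the stable range, and that range is really finite. For simply connected spin manifolds of dimension $d\geq 10$, the rational stable range is exactly $d-4$ \cite{KRW,GKK}; see \cite{LFME} for infinite cyclic fundamental groups. Beyond the stable range, new classes appear, such as those which Watanabe constructs from trivalent graphs \cite{Watanabe} and those which Budney and Gabai find on hyperbolic manifolds \cite{BG}. It is natural to ask whether the principle of Farrell and Jones has a form which governs the whole of $C(M)$.

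Such a form cannot be phrased with spectra over the orbit category, since $C(-)$ is not a homotopy functor. It is, however, a functor for embeddings of codimension zero. Call a compact $d$-manifold a \emph{thickened graph} if it is built from $0$- and $1$-handles. Taking the homotopy colimit over the $\infty$-category of all embeddings of thickened graphs into $M$, we obtain the \emph{graph assembly map}
\begin{equation}\label{eq:assembly}
 \hocolim_{V\hookrightarrow M} C(V)\longrightarrow C(M).
\end{equation}
Let $\ZZ[\Omega M]$ be the ring spectrum of integral chains on the loop space of $M$. Denote by $\Wh(M;\ZZ)$ the cofibre of the classical assembly map $M_+\wedge K(\ZZ)\to K(\ZZ[\Omega M])$. Our main result shows that this is the only obstruction.

\begin{theorem}\label{thm:main}
Let $M$ be a compact, connected, smooth manifold of even dimension $d\geq 6$. Then the graph assembly map fits into a homotopy fibre sequence
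\[
 \hocolim_{V\hookrightarrow M} C(V)\longrightarrow C(M)\longrightarrow\Omega^{\infty+2}\Wh(M;\ZZ)
\]
whose second map is surjective on path components. The same holds for the spaces $C^{\Top}(-)$ of topological pseudoisotopies.
\end{theorem}

The theorem is integral, there is no bound on the degree, and the fundamental group is arbitrary. If $M$ is aspherical with fundamental group $\pi$, then the homotopy groups of $\Wh(M;\ZZ)$ are the higher Whitehead groups $\Wh_i(\pi)$ of \cite{Wal78}. We obtain the following unstable isomorphism theorem.

\begin{theorem}\label{thm:aspherical}
Let $M$ be a compact, aspherical, smooth manifold of even dimension $d\geq 6$ with fundamental group $\pi$. The graph assembly map for $C(M)$, or for $C^{\Top}(M)$, is a weak equivalence if and only if $\Wh_i(\pi)=0$ for all $i\geq2$.

In particular, it is a weak equivalence if $\pi$ satisfies the $K$-theoretic Farrell--Jones Conjecture.
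\end{theorem}

The last hypothesis is known for virtually poly-$\ZZ$-groups and cocompact lattices in almost connected Lie groups \cite{BFL}, virtually solvable groups \cite{Weg15}, hyperbolic groups \cite{BLR}, $\mathrm{CAT}(0)$-groups \cite{Weg12} and subgroups of mapping class groups \cite{BB}, among others. Thus Theorem~\ref{thm:aspherical} covers all closed non-positively curved manifolds of even dimension at least six. Conversely, the unstable statement implies the linear conjecture for integral group rings, see Corollary~\ref{cor:converse}.

The closest precedents known to us are the stable theorems quoted above and, in degree zero, the work of Hatcher and Wagoner \cite{HW}. For aspherical $M$, their first obstruction takes values in $\Wh_2(\pi)$, which is the group of components of the error term in Theorem~\ref{thm:main}.

The proof does not use controlled topology, nor the stability theorem, nor the stable parametrised $h$-cobordism theorem. We attach many trivial handles of index $d/2$ to $M\times[0,1]$. The moduli space of the resulting manifold has the homology of $Q(M_+)$ by a theorem of Lobo Fernandes \cite{LF}, which extends work of Botvinnik and Perlmutter \cite{BP}. Hence graph assembly is a homology isomorphism for this moduli space. On the other hand, the moduli space is an extension of a pseudoisotopy space and a space of self-embeddings. We show that graph assembly fails for the self-embeddings exactly as it does for a general linear group. The two failures must then cancel.

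Playing off stable moduli spaces against self-embeddings is an idea of Weiss \cite{Weiss}. It was developed by Kupers \cite{Kupers} and brought to bear on pseudoisotopies of discs by Krannich \cite{Krannich}. Our use of simplicial resolutions is modelled on the treatment of relative $K$-theory by Goodwillie and Dundas \cite{Goo86,Dundas}. The essential analytic input is the disjunction theorem of Goodwillie and Klein \cite{GK}, which is valid for obstacles of codimension two.

We do not settle the case of odd $d$. The parity assumption comes from the theorem of Lobo Fernandes, which we use as stated in Theorem~\ref{thm:LF}.

\subsection{Structure of the article}
The first half of the article provides the tools. In Section~\ref{sec:graphs}, we define graph assembly for arbitrary functors on manifolds and give a criterion for two functors to have the same defect. Section~\ref{sec:disjunction} extends Goodwillie's disjunction lemma for concordance embeddings to obstacles of codimension two. In Section~\ref{sec:linear}, we compute the defect of the general linear group.

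The second half contains the proof. Section~\ref{sec:handlebodies} introduces the moduli spaces of handlebodies and compares their self-embeddings with general linear groups. The smooth case of Theorem~\ref{thm:main} is proved in Section~\ref{sec:comparison}. Section~\ref{sec:applications} treats topological pseudoisotopies and aspherical manifolds.

\setcounter{tocdepth}{1}
\tableofcontents

\section{Assembly over thickened graphs}\label{sec:graphs}
Throughout, $d\geq6$ and manifolds are smooth. Limits, colimits and fibres are formed in the $\infty$-category of spaces. A \emph{group} is a grouplike $E_1$-space. The handle dimension of a submanifold $P\subset N$ is taken relative to $P\cap\partial N$, and embeddings of $P$ are fixed on this part.

\subsection{Cubical diagrams}
A cube is \emph{$k$-cartesian} if the map from its initial vertex to the limit of the other vertices is $k$-connected. In particular, it is $0$-cartesian if this map is surjective on $\pi_0$. We view a map $X\to Y$ of $r$-cubes as an $(r+1)$-cube and use the following facts \cite[Propositions 1.6 and 1.18]{Goo92}.
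\begin{enumerate}
 \item[(C1)] If $Y$ and $X\to Y$ are $k$-cartesian, then so is $X$.
 \item[(C2)] The cube $X\to Y$ is $k$-cartesian if and only if the $r$-cube of fibres is $k$-cartesian for every point in the initial vertex of $Y$.
\end{enumerate}
If $Q_1,\dots,Q_r$ are disjoint submanifolds of $N$, then $N-Q_\bullet$ denotes the $r$-cube of the manifolds $N-\bigcup_{i\in S}Q_i$.

\begin{theorem}[{Goodwillie--Klein \cite[Theorems A and E and the remarks following them]{GK}}]\label{thm:GK}
Let $N$ be a manifold of dimension $m\geq4$. Let $Q_1,\dots,Q_r\subset N$ be disjoint compact submanifolds of handle dimensions $q_i$, and put $\Sigma:=\sum_i(m-q_i-2)$. Let $P$ be a compact manifold of handle dimension $p$ relative to a part of its boundary which is embedded in $\partial N$ away from the $Q_i$.
\begin{enumerate}
 \item For $r\geq1$, the cube $\Emb(P,N-Q_\bullet)$ is $(1-p+\Sigma)$-cartesian.
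 \item For $r\geq0$, the maps from $\Emb(P,N-Q_\bullet)$ to $\Map(P,N-Q_\bullet)$ and to $\Imm(P,N-Q_\bullet)$ are $(m-2p-1+\Sigma)$-cartesian.
\end{enumerate}
\end{theorem}

Call a map $X_\bullet\to Y_\bullet$ of simplicial spaces a \emph{hypercover} if the relative matching maps $X_l\to Y_l\times_{M_lY}M_lX$ are surjective on $\pi_0$ for all $l\geq0$. Hypercovers are stable under pullback. The next lemma is standard.

\begin{lemma}\label{lem:hypercover}
A hypercover induces an equivalence on geometric realisations.
\end{lemma}
\begin{proof}
Represent it by a Reedy fibration between Reedy fibrant bisimplicial sets. The relative matching maps are then Kan fibrations which are surjective on $\pi_0$, so they are surjective on $k$-simplices for every $k$. Thus each row $X_{\bullet,k}\to Y_{\bullet,k}$ is a trivial Kan fibration.
\end{proof}

\subsection{Resolutions}
We need a relative version of graph assembly. Let $V_0$ be either empty or a connected thickened graph.

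\begin{definition}
The $\infty$-category $\Mfd(V_0)$ has as objects the compact $d$-manifolds $U$ which contain $V_0$ in their interior. If $V_0\neq\varnothing$, we require $U$ to be connected. Its morphism spaces consist of the embeddings $\inter U\to\inter U'$ which are the identity on $V_0$.

Let $c(U)$ be the least $c\geq1$ such that $U$ is obtained from $V_0$ by attaching handles of index at most $c$. Let $\cG(V_0)$ be the full subcategory of the objects with $c(U)=1$. For a functor $X$ from $\Mfd(V_0)$ to spaces, let $X^\flat$ be the left Kan extension of its restriction to $\cG(V_0)$. It comes with a natural \emph{assembly map} $X^\flat\to X$.

We say that $X$ is \emph{assembled from graphs} if this map is an equivalence. If $X$ takes values in pointed spaces, the \emph{defect} $\delta X$ is the fibre of $X^\flat\to X$.
\end{definition}

For $V_0=\varnothing$ and $X=C$, the assembly map is \eqref{eq:assembly}.

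\begin{construction}\label{con:resolution}
Let $c\geq2$, and choose a decomposition of $U$ relative to $V_0$ into handles of index at most $c$, attached in order of index. Write each $c$-handle as $[-1,1]\times[-1,1]^{c-1}\times D^{d-c}$. Let $J\subset(-1,1)$ be a non-empty finite union of disjoint closed intervals. Define $U_J$ by removing a copy of $J\times[-\frac12,\frac12]^{c-1}\times D^{d-c}$ from every $c$-handle and passing to the closure.

The assignment $J\mapsto U_J$ is a functor on the poset of all such $J$, ordered by reverse inclusion. It sends the inclusions which are bijective on $\pi_0$ to isotopy equivalences. The localisation of the poset at these inclusions is $\Delta^{\mathrm{op}}$, by $J\mapsto\pi_0J$; this is the usual description of the bar construction by intervals, see \cite[Sections 2 and 3]{AF}. We obtain an augmented simplicial object $U_\bullet\to U$ in $\Mfd(V_0)$, which we call a \emph{resolution} of $U$.

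The manifold $U_l$ arises from $U$ by removing $l+1$ parallel cocores from each $c$-handle. Equivalently, each $c$-handle is replaced by $l$ handles of index $c-1$. Hence $c(U_l)\leq c-1$. The iterated face maps out of $U_l$ and the augmentation form a cube $U-Q_\bullet$ of dimension $r=l+1\geq1$, in which each $Q_i$ has handle dimension at most $d-c\leq d-2$. We call it a \emph{resolution cube}.
\end{construction}

\begin{definition}
Let $X\to Y$ be a natural transformation of functors on $\Mfd(V_0)$. It is \emph{tight} if $X(U-Q_\bullet)\to Y(U-Q_\bullet)$ is $0$-cartesian for every resolution cube. It is \emph{$\flat$-cartesian} if $X^\flat\to X\times_YY^\flat$ is an equivalence.
\end{definition}

Tightness says precisely that
\begin{equation}\label{eq:tight}
 X(U_\bullet)\longrightarrow X(U)\times_{Y(U)}Y(U_\bullet)
\end{equation}
is a hypercover for every resolution. So tight transformations are stable under pullback. A $\flat$-cartesian transformation of pointed functors induces an equivalence $\delta X\simeq\delta Y$.

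\begin{proposition}\label{prop:flat}
Let $X$, $Y$ and $F$ be functors on $\Mfd(V_0)$.
\begin{enumerate}
 \item\label{flat:res} For every resolution, $|X^\flat(U_\bullet)|\to X^\flat(U)$ is an equivalence.
 \item\label{flat:tight} Tight transformations are $\flat$-cartesian.
 \item\label{flat:sifted} The operation $(-)^\flat$ commutes with finite products, with sequential colimits, and with postcomposition by functors which preserve geometric realisations. In particular, $(BX)^\flat\simeq B(X^\flat)$ if $X$ takes values in groups. It preserves acyclic maps and homology isomorphisms.
 \item\label{flat:fibre} If $F\to X\to Y$ is a natural fibre sequence of pointed spaces and $Y$ takes connected values, then $F^\flat\to X^\flat\to Y^\flat$ and $\delta F\to\delta X\to\delta Y$ are fibre sequences.
 \item\label{flat:base} If $X$ is restricted from $\Mfd(\varnothing)$, then $X^\flat(U)$ is the same whether it is formed in $\Mfd(V_0)$ or in $\Mfd(\varnothing)$.
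 \item\label{flat:pi0} If $U$ is obtained from $V_0$ by attaching handles of index at least $2$, then $\pi_0X(V_0)\to\pi_0X^\flat(U)$ is surjective. Here $X(V_0)$ denotes the value on $V_0$ with a collar attached.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $V\in\cG(V_0)$, and let $h_V$ be the functor which it corepresents. Apply Theorem~\ref{thm:GK}(1) in the complement of $V_0$, with $p=1$ and $\Sigma\geq0$. It shows that $h_V\to *$ is tight, so $|h_V(U_\bullet)|\simeq h_V(U)$ by Lemma~\ref{lem:hypercover}. Since $X^\flat$ is a colimit of functors of the form $h_V$, this proves \eqref{flat:res}.

The other assertions follow by induction on $c(U)$. If $c(U)=1$, then $X^\flat(U)=X(U)$. Otherwise, choose a resolution with $c=c(U)$. For \eqref{flat:tight}, the induction hypothesis identifies
\[
 X^\flat(U_\bullet)\longrightarrow X(U)\times_{Y(U)}Y^\flat(U_\bullet)
\]
with a pullback of \eqref{eq:tight}. So it is a hypercover. Colimits of spaces commute with pullback, hence its realisation is the map $X^\flat(U)\to X(U)\times_{Y(U)}Y^\flat(U)$.

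For \eqref{flat:sifted} and \eqref{flat:fibre}, use that geometric realisation has the corresponding properties. In particular, it preserves levelwise fibre sequences whose base is levelwise connected \cite[Lemma 5.5.6.17]{HA}. Part \eqref{flat:base} holds because \eqref{flat:res} applies to both versions of $X^\flat$. For \eqref{flat:pi0}, induct on the largest index in the given decomposition. The map $\pi_0X^\flat(U_0)\to\pi_0X^\flat(U)$ is surjective, and $U_0$ is isotopy equivalent to $U$ without its handles of top index.
\end{proof}

A resolution cube is strongly cocartesian as a cube of spaces, and its maps are $1$-connected. By the higher Blakers--Massey theorem \cite[Theorem 2.3]{Goo92}, it is $1$-cartesian. So the functor $U\mapsto U$ is assembled from graphs. Suppose that $V_0\neq\varnothing$ and choose a base point in $V_0$. By Proposition~\ref{prop:flat}, the functors
\begin{equation}\label{eq:examples}
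 \Omega U,\qquad\Omega^\infty(E\wedge\Omega U_+),\qquad\Omega^\infty_0(E\wedge U_+)
\end{equation}
are then assembled from graphs for every connective spectrum $E$. Here we use that $\Omega^\infty$ preserves geometric realisations of connective spectra \cite[Proposition 1.4.3.9]{HA}.

\section{Disjunction in codimension two}\label{sec:disjunction}
Let $X$ be a compact $d$-manifold and $P\subset X$ a compact submanifold of handle dimension $p\leq d-3$. The space $\CE(P,X)$ of \emph{concordance embeddings} consists of the embeddings $P\times I\to X\times I$ which preserve both ends and agree with the inclusion near $P\times\{0\}\cup(P\cap\partial X)\times I$. It is connected by Hudson's theorem \cite{Hudson}. By isotopy extension, there is therefore a fibre sequence
\begin{equation}\label{eq:CE}
 \CE(P,X)\longrightarrow BC(X-P)\longrightarrow BC(X),
\end{equation}
where $X-P$ stands for the complement of an open regular neighbourhood.

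For $q_i\leq d-3$, the next proposition is Goodwillie's disjunction lemma \cite{Goo90}. We deduce the general case from Theorem~\ref{thm:GK} by the delooping trick of Burghelea, Lashof and Rothenberg, in the form given in \cite[Section 2]{GKK}.

\begin{proposition}\label{prop:CE}
Let $P,Q_1,\dots,Q_r\subset X$ be disjoint compact submanifolds of handle dimensions $p\leq d-3$ and $q_i\leq d-2$. Put $\Sigma:=\sum_i(d-q_i-2)$. Then the cube $\CE(P,X-Q_\bullet)$ is $(d-p-2+\Sigma)$-cartesian.
\end{proposition}
\begin{proof}
If $P$ is obtained from $P'$ by attaching a handle, then the restriction map $\CE(P,X)\to\CE(P',X)$ has connected base. Its fibre is the space of concordance embeddings of the handle into $X-P'$, and this space does not change when the handle is replaced by its core. By (C1) and (C2), we may therefore assume that $P=D^p$ with $P\cap\partial X=\partial D^p$. We induct on $p$. Note that replacing $X$ and $Q_i$ by $X\times I$ and $Q_i\times I$ does not change $\Sigma$.

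Let $p=0$. Then $\CE(P,X)$ is a space of embedded arcs in $X\times I$ which start at a given point and end anywhere in $X\times\{1\}$. The corresponding space of paths is contractible. Both spaces fibre over $X$ by evaluation at the end point. On the fibres, Theorem~\ref{thm:GK}(2) shows that the map from the cube of arcs to the cube of paths is $((d+1)-3+\Sigma)$-cartesian. The claim follows from (C1) and (C2).

Let $p\geq1$. There is a crude estimate. Restriction to the upper end maps our cube to $\Emb(D^p,X-Q_\bullet)$, and the fibres are cubes of embeddings of $D^p\times I$ into $(X-Q_\bullet)\times I$. By Theorem~\ref{thm:GK}(1), our cube is $(\Sigma-p)$-cartesian.

Fix $k$. We show by downward induction on $\Sigma$ that all cubes $\CE(D^p,X-Q_\bullet)$ with $d-p-2+\Sigma\geq k$ are $k$-cartesian. The crude estimate settles this for $\Sigma\geq k+p$.

Cut $D^p$ along $D^{p-1}$ into two half-discs. The space of concordance embeddings of either half is contractible, since a half-disc is a collar on its intersection with $\partial X$. So restriction defines a map of cubes
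\[
 \tau\colon\CE(D^p,X-Q_\bullet)\longrightarrow\Omega\CE(D^{p-1},X-Q_\bullet).
\]
Let $X'$ be the complement of an open tubular neighbourhood of $D^{p-1}$, and let $D_+,D_-\subset X'$ be the two discs which remain of $D^p$. By isotopy extension, $\tau$ is equivalent to the inclusion
\[
 \CE(D_+,X'-D_--Q_\bullet)\longrightarrow\CE(D_+,X'-Q_\bullet).
\]
This is an $(r+1)$-cube of the kind under consideration, with $D_-$ as an additional obstacle. Its value of $\Sigma$ is larger by $d-p-2\geq1$, so it is $k$-cartesian. The target of $\tau$ is $(d-p-2+\Sigma)$-cartesian by the induction on $p$. Now apply (C1).
\end{proof}

\begin{corollary}\label{cor:CE}
Let $X(U)$ be obtained from $U\in\Mfd(V_0)$ by a fixed modification inside $V_0$, and let $P\subset X(U)$ be the part which replaces $V_0$. If $P$ has handle dimension at most $d-3$, then $BC(U-V_0)\to BC(X(U))$ is tight.
\end{corollary}
\begin{proof}
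The submanifolds $Q_i$ of a resolution cube are disjoint from $P$. Combine \eqref{eq:CE} and (C2) with Proposition~\ref{prop:CE}.
\end{proof}

\section{The linear assembly map}\label{sec:linear}
From now until the end of Section~\ref{sec:comparison}, we fix a compact connected $d$-manifold $M$ with a handle decomposition. Let $V_0\subset\inter M$ be a slightly shrunken copy of the union of its $0$- and $1$-handles. We work in $\Mfd(V_0)$. Note that Proposition~\ref{prop:flat}\eqref{flat:pi0} applies to $M$.

Put $R(U):=\ZZ[\Omega U]$, so that $\pi_0R(U)=\ZZ[\pi_1U]$. We use the same symbol for the underlying space. Let $G_g(U)\subset\GL_g(R(U))$ be the union of the components whose class in the Whitehead group of $\pi_1U$ vanishes. Let $G_\infty(U)$ be the colimit over $g$.

If $U\in\cG(V_0)$, then $R(U)$ is the group ring of a free group. By Waldhausen's theorem \cite{Wal78}, the assembly map $U_+\wedge K(\ZZ)\to K(R(U))$ is then an equivalence. In particular, $G_g(U)=\GL_g(R(U))$ in this case.

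\begin{proposition}\label{prop:linear}
Let $L:=\delta BG_\infty(M)$.
\begin{enumerate}
 \item The space $L$ is connected, and $\pi_1BG^\flat_\infty(M)$ acts trivially on its homotopy groups.
 \item There is an equivalence $\Omega L\simeq\Omega^{\infty+2}\Wh(M;\ZZ)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $\Lambda:=\ZZ[\pi_1V_0]$. The group $\pi_0G_\infty(M)$ is generated by elementary matrices and the units $\pm\gamma$ with $\gamma\in\pi_1M$. These lift to $\GL_\infty(\Lambda)$ because $\pi_1V_0\to\pi_1M$ is surjective. So $L$ is connected.

By Proposition~\ref{prop:flat}\eqref{flat:pi0}, the group $\pi_1BG_\infty^\flat(M)$ is a quotient of $\GL_\infty(\Lambda)$. Let $y\in\pi_kL$ be a class which comes from $\delta BG_g(M)$. We show that $\GL_\infty(\Lambda)$ fixes $y$.

For $h\geq g$, consider the affine group $A_h(U):=R(U)^h\rtimes G_h(U)$, which maps to $G_{h+1}(U)$ with the translations in the last column. The fibre of the projection $BA_h\to BG_h$ is $B(R^h)$, which is assembled from graphs by \eqref{eq:examples}. So the projection induces an equivalence $\delta BA_h\simeq\delta BG_h$. This equivalence is compatible with the actions of the fundamental groups, so the translations $\Lambda^h$ act trivially on $\pi_k\delta BA_h(M)$. The stabilisation map $BG_h\to BG_{h+1}$ factors through $BA_h$. Hence $y$ is fixed by the elementary matrices $e_{i,h+1}(a)$ with $i\leq h$ and $a\in\Lambda$.

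The same argument with rows shows that $y$ is fixed by all $e_{h+1,i}(a)$. Since $e_{ij}(a)=[e_{i,h+1}(a),e_{h+1,j}(1)]$, it is fixed by every elementary matrix. It is also fixed by the matrices which involve only coordinates greater than $g$, because these commute with $G_g$. By Whitehead's lemma, the two kinds of matrices generate $\GL_\infty(\Lambda)$. This proves (1).

By (1), the Moore--Postnikov tower of $BG^\flat_\infty(M)\to BG_\infty(M)$ consists of principal fibrations with Eilenberg--Mac Lane fibres, classified by cohomology classes with untwisted coefficients. Such classes descend along acyclic maps, and acyclic maps are stable under pullback. Inductively, the whole tower is pulled back from a tower of principal fibrations over $BG_\infty(M)^+$. The limit of the latter tower is nilpotent and receives an acyclic map from $BG^\flat_\infty(M)$. So it is the plus construction, and $L$ is the fibre of
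\[
 BG^\flat_\infty(M)^+\longrightarrow BG_\infty(M)^+.
\]
The target is the covering space of $\Omega^\infty_0K(R(M))$ which corresponds to the image of the classical assembly map in $K_1$.

To identify the source, note that $BG_\infty(U)\to\Omega^\infty_0K(R(U))$ is acyclic for $U\in\cG(V_0)$. By Proposition~\ref{prop:flat}\eqref{flat:sifted}, Waldhausen's theorem and \eqref{eq:examples}, we obtain an acyclic map
\[
 BG^\flat_\infty(M)\longrightarrow(\Omega_0^\infty KR)^\flat(M)\simeq\Omega^\infty_0(M_+\wedge K(\ZZ)).
\]
By naturality, the map from its target to $\Omega^\infty_0K(R(M))$ is the classical assembly map. Hence $L\simeq\Omega^{\infty+1}_0\Wh(M;\ZZ)$, which proves (2).
\end{proof}

\section{Moduli spaces of handlebodies}\label{sec:handlebodies}
Suppose now that $d=2n$, so $n\geq3$.

\subsection{The stable homology}
Choose concentric discs $D_0\supset D_1\supset\cdots$ in the interior of $V_0$. For $U\in\Mfd(V_0)$, define a submanifold $N_g(U)\subset U\times\RR$ as follows. Start with $(U-\inter D_g)\times[0,1]$. For $1\leq i\leq g$, attach a standard copy of $S^n\times D^{n+1}$ to the top face by boundary connected sum, inside $(D_{i-1}-D_i)\times[1,2]$.

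Let $\partial^vN_g(U)$ be the union of the bottom face and the side faces, and let $\partial^hN_g(U)$ be the rest of the boundary. Then $N_g(U)$ is a collar on $\partial^vN_g(U)$ with $g$ trivial $n$-handles attached. Moreover,
\[
 \partial^hN_g(U)=(U-\inter D_g)\,\#\,g(S^n\times S^n),
\]
and the pair $(N_g(U),\partial^hN_g(U))$ is $n$-connected.

Let $\theta_U$ be the vector bundle $TU\oplus\RR$ over $U$. The projection to $U$ is covered by a bundle map $\ell\colon TN_g(U)\to\theta_U$. Write $\Bun$ for spaces of fibrewise isomorphisms. Define $\cM_g(U)$ to be the component of $\ell$ in the homotopy orbit space
\[
 \Bun(TN_g(U),\theta_U)/\!\!/\Diff(N_g(U)).
\]
Here bundle maps and diffeomorphisms are prescribed near $\partial^v$ and are free on $\partial^h$. We call the points of the group $\Omega\cM_g(U)$ \emph{$\theta$-diffeomorphisms}. Extension by the identity makes $\cM_g$ a functor of $U$ and gives natural maps $\cM_g\to\cM_{g+1}$. Let $\cM_\infty$ be their colimit.

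\begin{theorem}[{Lobo Fernandes \cite{LF}}]\label{thm:LF}
For $n\geq3$, the parametrised Pontryagin--Thom construction induces an isomorphism on integral homology
\[
 \cM_\infty(U)\longrightarrow Q_0(U_+)=\Omega_0^\infty\Sigma^\infty U_+.
\]
\end{theorem}

This is a special case of the main theorem of \cite{LF} in its form with tangential structures. That theorem treats connected $(2n+1)$-dimensional triads with $n\geq3$ for which $(N,\partial^hN)$ is $1$-connected and the structure map is $n$-connected as a map of pairs. We apply it to $N_0(U)$, whose structure map is $(2n-1)$-connected on both $N_0(U)$ and $\partial^hN_0(U)$. The tangential structure on the boundary is the one induced by $\theta_U$, so it is parametrised by the sphere bundle of $\theta_U$. The associated Thom spectrum is $\Sigma^\infty U_+$, see \cite{Genauer}.

Concretely, the map sends a bundle of manifolds to its Becker--Gottlieb transfer relative to the bottom face. This is composed with the structure map to $U$ and translated to the base component. The transfer can be formed with a vector field which is vertical near $\partial^v$. It is then unchanged when a product $(U'-U)\times[0,1]$ is glued on. So the map of Theorem~\ref{thm:LF} is natural in $U$.

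\begin{corollary}\label{cor:homology}
The assembly map $\cM_\infty^\flat(M)\to\cM_\infty(M)$ is an isomorphism on integral homology.
\end{corollary}
\begin{proof}
The functor $U\mapsto Q_0(U_+)$ is assembled from graphs by \eqref{eq:examples}, and $(-)^\flat$ preserves homology isomorphisms.
\end{proof}

\subsection{Self-embeddings}
Consider the self-embeddings of $N_g(U)$ which are the identity near $\partial^v$. They need not preserve $\partial^h$. A \emph{$\theta$-embedding} is such an embedding $e$ together with a path from $e^*\ell$ to $\ell$. The $\theta$-embeddings form a monoid $\overline{E}_g(U)$.

A $\theta$-embedding is in particular a self-map of $N_g(U)$ over $U$, fixed on the bottom face. Let $Z_g(U)$ be the homotopy fibre of $N_g(U)\to U$. Its integral chains, relative to the part lying over the bottom face, form the free $R(U)$-module $\Sigma^nR(U)^g$ generated by the handles. We obtain a natural map of monoids
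\[
 \rho\colon\overline{E}_g(U)\longrightarrow\mathrm{Mat}_g(R(U))
\]
which is compatible with stabilisation in $g$. Put $E_g(U):=\rho^{-1}(G_g(U))$.

\begin{lemma}\label{lem:fibration}
The monoid $E_g(U)$ is a group, and there is a fibre sequence
\[
 BC(\partial^hN_g(U))\longrightarrow\cM_g(U)\longrightarrow BE_g(U)
\]
which is natural in $U$ and compatible with stabilisation.
\end{lemma}
\begin{proof}
Restricting a diffeomorphism to the complement of a collar on $\partial^h$ gives a fibration from diffeomorphisms to embeddings. Its fibre over the inclusion is $C(\partial^hN_g(U))$, and adding $\theta$-structures on both sides does not change the fibre. The image consists of the embeddings whose complement is a trivial $h$-cobordism. So it suffices to show that these form $E_g(U)$.

An embedding $e$ induces the identity on $\pi_1N_g(U)=\pi_1\partial^hN_g(U)=\pi_1U$. The homology of the universal cover of $N_g(U)$, relative to the preimage of the bottom face, is $\ZZ[\pi_1U]^g$ in degree $n$. The map $e$ acts on it by the matrix $\pi_0\rho(e)$. Hence $e$ is a simple homotopy equivalence if and only if $\rho(e)\in G_g(U)$. Since $(N_g(U),\partial^hN_g(U))$ is $2$-connected, this holds if and only if the complement of $e$ is an $s$-cobordism. Now apply the $s$-cobordism theorem.
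\end{proof}

\begin{proposition}\label{prop:embeddings}
The transformation $BE_g\to BG_g$ is $\flat$-cartesian.
\end{proposition}
\begin{proof}
Let $P\subset N_g(U)$ be the union of the $g$ copies of $S^n\times D^{n+1}$ with $g$ columns which join them to the bottom face. It does not depend on $U$, and it has handle dimension $n$ relative to the feet of the columns. By uniqueness of collars, restriction to $P$ identifies $\overline{E}_g(U)$ with the fibre over $\ell$ of
\[
 \Emb(P,N_g(U))\longrightarrow\Imm(P,N_g(U))\longrightarrow\Bun(TP,\theta_U).
\]
The tangent bundle of $N_g(U)$ is pulled back from $\theta_U$. So, by immersion theory, the fibre of the second map is the space of maps $P\to N_g(U)$ over $U$ which are fixed on the feet. This space is $(\Omega^nZ_g(U))^g$. We obtain a factorisation of $\rho$, as a map of spaces, into
\[
 \overline{E}_g(U)\xrightarrow{\ \alpha\ }(\Omega^nZ_g(U))^g\xrightarrow{\ \beta\ }\mathrm{Mat}_g(R(U)),
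\]
where $\alpha$ is a pullback of $\Emb(P,N_g(U))\to\Imm(P,N_g(U))$. Let $T_g(U):=\beta^{-1}(G_g(U))$. We treat the maps $E_g\to T_g$ and $T_g\to G_g$ separately.

A resolution cube for $U$ gives the cube obtained from $N_g(U)$ by removing the submanifolds $Q_i\times[0,1]$. These have handle codimension at least $2$, so $\Sigma\geq0$. Apply Theorem~\ref{thm:GK}(2) with $m=2n+1$ and $p=n$. Since $m-2p-1=0$, the map from embeddings to immersions is tight and surjective on $\pi_0$. Both properties pass to the pullback $E_g\to T_g$. In particular, this map is $\flat$-cartesian.

The map $\beta$ is induced by the Hurewicz map
\[
 Z_g(U)\longrightarrow\Omega^\infty\Sigma^nR(U)^g.
\]
Both spaces are $(n-1)$-connected and the map is surjective on $\pi_n$. So its fibre $F(U)$ is $(n-1)$-connected.

The functor $N_g$ is assembled from graphs, by the Blakers--Massey argument which we used for $U$ itself. By Proposition~\ref{prop:flat}\eqref{flat:fibre} and \eqref{eq:examples}, the same follows in turn for $Z_g$, for $F$ and for $\Omega^{n-1}F$. There is a natural fibre sequence
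\[
 T_g(U)\longrightarrow G_g(U)\longrightarrow(\Omega^{n-1}F(U))^g
\]
whose base is connected and assembled from graphs. By Proposition~\ref{prop:flat}\eqref{flat:fibre} again, $T_g\to G_g$ is $\flat$-cartesian. It is also surjective on $\pi_0$.

Altogether, $E_g^\flat\simeq E_g\times_{G_g}G_g^\flat$, and $\pi_0E_g\to\pi_0G_g$ is surjective. Thus $BE_g\times_{BG_g}BG_g^\flat$ is connected with loop space $E_g^\flat$, which proves the proposition.
\end{proof}

\section{The comparison theorem}\label{sec:comparison}
We now combine the homological information from Corollary~\ref{cor:homology} with the calculation of the linear defect.

Put $C'(U):=C(U-V_0)$. Extension by the identity gives natural maps
\[
 BC(U)\longleftarrow BC'(U)\longrightarrow BC(\partial^hN_g(U)).
\]
Both are tight by Corollary~\ref{cor:CE}. For the first map, the part in question is $V_0$, which has handle dimension at most $1$. For the second, it is $\partial^hN_g(V_0)$, which has handle dimension at most $n\leq d-3$ relative to $\partial D_g$. Hence the three functors have the same defect at $M$, independently of $g$. We denote it by
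\[
 \Delta:=\delta BC'(M)\simeq\delta BC(M).
\]
Let $Y:=\delta\cM_\infty(M)$. Take defects in Lemma~\ref{lem:fibration} and let $g$ tend to infinity. By Propositions~\ref{prop:flat}\eqref{flat:fibre} and \ref{prop:embeddings}, we obtain a fibre sequence
\begin{equation}\label{eq:main}
 \Delta\longrightarrow Y\longrightarrow L.
\end{equation}
Write $\Gamma^\flat:=\pi_1\cM^\flat_\infty(M)$ and $\Gamma:=\pi_1\cM_\infty(M)$. The group $\Gamma^\flat$ acts by conjugation on the homotopy groups of all three terms of \eqref{eq:main}, compatibly with the maps between them.

\begin{theorem}\label{thm:comparison}
The space $Y$ is contractible. In other words, $\cM^\flat_\infty(M)\to\cM_\infty(M)$ is an equivalence.
\end{theorem}
\begin{proof}
By Proposition~\ref{prop:flat}\eqref{flat:pi0}, every element of $\Gamma^\flat$ is represented by a $\theta$-diffeomorphism which is supported in $N_g(V_0)$ for some $g$. On the other hand, $C'(U)$ acts on $N_g(U)$ with support in $(U-V_0)\times[0,1]$. These supports are disjoint. So, for every $U$, conjugation by such a $\theta$-diffeomorphism fixes $C'(U)$ pointwise. It follows that $\Gamma^\flat$ acts trivially on $\pi_k\Delta$ for all $k\geq1$. It also acts trivially on $\pi_kL$, by Proposition~\ref{prop:linear}(1).

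We show next that $Y$ is connected. Let $\Gamma'\subset\Gamma$ be the image of $\Gamma^\flat$, so that $\pi_0Y$ is the set of cosets of $\Gamma'$. Let $A\subset\Gamma$ be the image of $\pi_0C'(M)$. The maps $\pi_0C'(M)\to\pi_0\Delta\to\pi_0Y$ are surjective, the second one because $L$ is connected. Hence $\Gamma=A\,\Gamma'$, and $A$ commutes with $\Gamma'$ by the previous paragraph.

The group $\pi_0C'(M)$ is abelian. Indeed, by Hudson's theorem every class is supported near a $2$-complex, and two such complexes can be made disjoint since $d\geq5$. So $\Gamma'$ is normal in $\Gamma$ with abelian quotient. By Corollary~\ref{cor:homology}, it surjects onto the abelianisation of $\Gamma$. Therefore $\Gamma'=\Gamma$.

Suppose that $Y$ is not contractible, and let $k\geq1$ be minimal with $\pi_kY\neq0$. By the relative Hurewicz theorem, the largest quotient of $\pi_kY$ on which $\Gamma^\flat$ acts trivially is
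\[
 H_{k+1}(\cM_\infty(M),\cM^\flat_\infty(M);\ZZ).
\]
This group vanishes by Corollary~\ref{cor:homology}. The image of $\pi_kY$ in $\pi_kL$ is a quotient with trivial action, so it is zero. By \eqref{eq:main}, the group $\pi_kY$ is then a quotient of $\pi_k\Delta$. Thus $\Gamma^\flat$ acts trivially on $\pi_kY$ itself, and $\pi_kY=0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for smooth pseudoisotopies]
By Theorem~\ref{thm:comparison}, the sequence \eqref{eq:main} and Proposition~\ref{prop:linear}(2), we have
\[
 \delta BC(M)\simeq\Delta\simeq\Omega L\simeq\Omega^{\infty+2}\Wh(M;\ZZ).
\]
By Proposition~\ref{prop:flat}\eqref{flat:sifted}, the space $\delta BC(M)$ is the fibre of $B(C^\flat(M))\to BC(M)$. This gives a fibre sequence $C^\flat(M)\to C(M)\to\delta BC(M)$ whose second map is surjective on $\pi_0$. By Proposition~\ref{prop:flat}\eqref{flat:base}, its first map is \eqref{eq:assembly}.
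\end{proof}

\section{Applications}\label{sec:applications}
We first pass to topological pseudoisotopies. The following proposition completes the proof of Theorem~\ref{thm:main}.

\begin{proposition}\label{prop:top}
The transformation $BC\to BC^{\Top}$ is tight. In particular, $\delta BC(M)\simeq\delta BC^{\Top}(M)$.
\end{proposition}
\begin{proof}
Let $\Phi$ be the fibre of $\Top(d)/O(d)\to\Top(d+1)/O(d+1)$. It is $d$-connected \cite[Essay V, \S5]{KS}. By smoothing theory \cite{BL}, there is a natural fibre sequence
\[
 S(U)\longrightarrow BC(U)\longrightarrow BC^{\Top}(U).
\]
Here $S(U)$ is the space of compactly supported sections of a bundle over $\inter U$ with fibre $\Phi$; this space is connected. By (C2), it suffices to show that $S(U-Q_\bullet)$ is $0$-cartesian for every resolution cube.

Let $S_i$ be the space of sections over $Q_i$ which are trivial near $\partial U$. It is connected as well. Our cube is the fibre of the restriction map from the constant cube $S(U)$ to the cube $T\mapsto\prod_{i\in T}S_i$. If $r\geq2$, both of these cubes are cartesian, and so is the fibre. If $r=1$, the map $S(U-Q_1)\to S(U)$ is surjective on $\pi_0$ because its target is connected.
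\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:aspherical}]
Since $M$ is aspherical, $\ZZ[\Omega M]\simeq\ZZ[\pi]$. The homotopy groups of the error term in Theorem~\ref{thm:main} are therefore the groups $\Wh_i(\pi)$ with $i\geq2$. This proves the first assertion.

The group $\pi$ is torsion-free and the ring $\ZZ$ is regular. In this situation, the $K$-theoretic Farrell--Jones Conjecture implies that $B\pi_+\wedge K(\ZZ)\to K(\ZZ[\pi])$ is an equivalence, see \cite{LR}.
\end{proof}

By Proposition~\ref{prop:flat}\eqref{flat:res}, the source of the graph assembly map is an iterated geometric realisation. This makes Theorem~\ref{thm:aspherical} quite explicit. For example, let $F$ be a closed orientable surface of genus $h\geq1$, and let $d\geq6$ be even. Then
\[
 C(F\times D^{d-2})\simeq\bigl|\,[l]\mapsto C\bigl(\natural^{\,2h+l}\,S^1\times D^{d-1}\bigr)\bigr|.
\]
In general, vanishing results for thickened graphs carry over to aspherical manifolds in any range of degrees.

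\begin{corollary}
Let $M$ be as in Theorem~\ref{thm:aspherical}, and assume that $\Wh_i(\pi)=0$ for $i\geq2$. Let $k\geq0$, and let $\Lambda$ be a subring of $\QQ$. Suppose that $\pi_iC(V)\otimes\Lambda=0$ for all $i\leq k$ and all connected thickened graphs $V\subset M$. Then $\pi_iC(M)\otimes\Lambda=0$ for all $i\leq k$. The same holds for $C^{\Top}$.
\end{corollary}
\begin{proof}
For a resolution of $U$, the simplicial group $C^\flat(U_\bullet)$ has a spectral sequence $\pi_qC^\flat(U_l)\Rightarrow\pi_{l+q}C^\flat(U)$. By induction on $c(U)$, we get $\pi_iC^\flat(U)\otimes\Lambda=0$ for $i\leq k$ and all connected $U\subset M$. Take $U=M$ and apply Theorem~\ref{thm:aspherical}.
\end{proof}

Finally, the unstable isomorphism statement is equivalent to the linear conjecture, including its negative degrees.

\begin{corollary}\label{cor:converse}
Let $\pi$ be a group with a finite classifying space. The following are equivalent.
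\begin{enumerate}
 \item For every $k\geq0$, the assembly map
 \[
  H_*(B(\pi\times\ZZ^k);K(\ZZ))\longrightarrow K_*(\ZZ[\pi\times\ZZ^k])
 \]
 is an isomorphism in all degrees $*\in\ZZ$.
 \item The graph assembly map \eqref{eq:assembly} is a weak equivalence for every compact aspherical manifold of even dimension at least six whose fundamental group is $\pi\times\ZZ^k$ for some $k\geq0$.
\end{enumerate}
\end{corollary}
\begin{proof}
The first statement implies the second by Theorem~\ref{thm:aspherical}. For the converse, apply that theorem to even-dimensional thickenings of $B\pi\times T^k$. It shows that $\Wh_i(\pi\times\ZZ^k)=0$ for all $i\geq2$ and $k\geq0$.

Define $\Wh_i$ for all $i\in\ZZ$ by means of non-connective $K$-theory; this changes nothing for $i\geq2$. By the Bass--Heller--Swan decomposition, $\Wh_{i-1}(H)$ is a direct summand of $\Wh_i(H\times\ZZ)$ for every group $H$. Hence $\Wh_i(\pi\times\ZZ^k)=0$ for all $i\in\ZZ$ and $k\geq0$.
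\end{proof}

\end{document}
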